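# $q$-expansions, vector bundles and the Cohen–Macaulay property of potentially semistable deformation rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\ge5$. We prove that Kisin's deformation rings for two-dimensional representations of $G_{\mathbf Q_p}$ are Cohen–Macaulay in every regular weight in two cases. The first is that of a fixed irreducible Weil–Deligne representation, with no condition on the residual representation. The second is that of semistable deformations of a ramified residual representation. Hu and Paškūnas treated the principal series types. Together, these results show that if the residual representation has scalar endomorphisms, then the potentially semistable deformation ring is Cohen–Macaulay for every reducible inertial type. We show by an example that this fails for irreducible types. The main ingredient is a description of Hecke algebras without the operator at $p$ by means of vector bundles on modular curves.

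## 1. Introduction

The potentially semistable deformation rings of Kisin [K1] enter the Taylor–Wiles method in two ways. Their irreducible components determine which modularity lifting theorems can be proved, and their depth determines how precise these theorems are. Patching gives $R[1/p]=\mathbf T[1/p]$, and this improves to $R=\mathbf T$ when the local rings are Cohen–Macaulay; see [Sn, §5] and [HP, §8]. The local rings are defined as closures of their generic fibres, so their depth is hard to determine, even for $\mathrm{GL}_2(\mathbf Q_p)$.

Let $\bar r:G_{\mathbf Q_p}\to \mathrm{GL}_2(\mathbf F)$ be a residual representation. Let $R(\bar r,k,\tau)$ be the framed ring of potentially semistable lifts with fixed determinant, Hodge–Tate weights $\{0,k-1\}$ and inertial type $\tau$. When $\bar r$ has scalar endomorphisms, Hu and Paškūnas [HP, Theorem 1.1] proved that this ring is Cohen–Macaulay if $\tau$ is a sum of two *distinct* characters which extend to the Weil group. Their proof uses the admissibility of universal unitary completions. As they explain, this fails for all the remaining types, namely the scalar and the supercuspidal ones. For those types there are explicit computations in small weight and tame level, such as [BM], [GP] and [Sav].

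In this article we treat the remaining types, for $p\ge5$ and all $k\ge2$. We prove (see Theorem 6.2) that:

- the ring of lifts with a fixed irreducible Weil–Deligne representation is Cohen–Macaulay, for every $\bar r$ and every conductor;
- the semistable ring $R(\bar r,k,\mathbf 1\oplus\mathbf 1)$ is Cohen–Macaulay whenever $\bar r$ is ramified.

It follows that, for $\bar r$ with scalar endomorphisms, $R(\bar r,k,\tau)$ is Cohen–Macaulay whenever $\tau$ is reducible (Corollary 6.3). An irreducible $\tau$ extends to two Weil–Deligne representations with the given determinant. The corresponding two Cohen–Macaulay schemes can meet in a scheme with an embedded point. This gives a ring $R(\bar r,2,\tau)$, with $\bar r$ irreducible, which is not Cohen–Macaulay (Theorem 7.1).

Our starting point is an idea of Emerton, developed by Bao [Bao]: one patches coherent cohomology, as in [CG], and uses the $q$-expansion principle to see that the patched module is cyclic. This shows that the crystalline ring becomes Cohen–Macaulay after the trace of Frobenius is adjoined. To reach a deformation ring itself, one must show that the Hecke algebra *without* the operator at $p$ is free over the diamond operators. Its dual is the lattice of forms whose coefficients $a_n$ are integral for $p\nmid n$. We describe this lattice by a vector bundle on a modular curve. In the supercuspidal case the Kirillov model shows that the bundle is dual to one with no sections modulo $p$. In the semistable case we obtain it by successive modifications whose graded pieces are powers of the Hodge bundle, and only weight one can obstruct freeness.

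We do not settle the analogous question for the *crystalline* ring, which is a union of components of the semistable ring. There the best result we know is Bao's, for $k<p\,k(\bar r)$, where $k(\bar r)$ is the Serre weight. We also do not treat $p=2,3$.

Section 2 introduces the local rings and globalises $\bar r$, and section 3 introduces the Hecke algebras. Sections 4 and 5 prove freeness in the supercuspidal and semistable cases, and section 6 deduces the main theorem by patching. Section 7 contains the counterexample, and section 8 the application to global deformation rings. An appendix reduces the main theorem to semisimple $\bar r$.

## Notation and Conventions

Throughout, $p\ge5$, and $L/\mathbf Q_p$ is a finite extension with ring of integers $\mathcal O$, uniformiser $\varpi$ and residue field $\mathbf F$. We enlarge $L$ when convenient; this does not affect the Cohen–Macaulay property. The zero ring counts as Cohen–Macaulay. We fix an isomorphism $\overline{\mathbf Q}_p\cong\mathbf C$.

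The cyclotomic character $\chi_{\rm cyc}$ has Hodge–Tate weight $1$. For a newform $g$ of weight $k\geq 2$, the representation $\rho_g$ has Hodge–Tate weights $\{0,k-1\}$, and $\operatorname{tr}\rho_g(\mathrm{Frob}_\ell)=a_\ell(g)$ for almost all $\ell$. We normalise the local Langlands correspondence so that $\mathrm{WD}(\rho_g|_{G_{\mathbf Q_p}})$ corresponds to the local component $\pi_{g,p}$ [Sai].

We write $\omega$ for the Hodge bundle on a modular curve. In $G=\mathrm{GL}_2(\mathbf Q_p)$ we put
$$P=\begin{pmatrix}*&*\\0&1\end{pmatrix},\qquad T_0=\begin{pmatrix}\mathbf Z_p^\times&0\\0&1\end{pmatrix},\qquad N_0=\begin{pmatrix}1&\mathbf Z_p\\0&1\end{pmatrix}.$$

## 2. Deformation rings

### 2.1. Local conditions

Fix $\bar r$, an integer $k\ge2$, and a de Rham lift $\delta$ of $\det\bar r$ of Hodge–Tate weight $k-1$. All lifts of $\bar r$ will have determinant $\delta$. By [K1], the framed deformation ring has a unique reduced $\mathcal O$-flat quotient $R(\bar r,k,\tau)$ whose $\overline{\mathbf Q}_p$-points are the potentially semistable lifts of weights $\{0,k-1\}$ and type $\tau$. If nonzero, it is equidimensional of dimension $5$. Other regular weights are reduced to these by twisting.

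Suppose that $\tau$ is the type of an irreducible Weil–Deligne representation $D$ with determinant $\mathrm{WD}(\delta)$. The only other such representation is $D\otimes\eta$, where $\eta$ is the unramified quadratic character. We have $D\cong D\otimes\eta$ exactly when $\tau$ is reducible. The isomorphism class of the Weil–Deligne representation is locally constant on the generic fibre. So the lifts with Weil–Deligne representation $D$ form a union of components, defining a reduced $\mathcal O$-flat quotient $R(\bar r,k,D)$.

We consider two local conditions $\mathcal C$, and write $R(\bar r,\mathcal C)$ for the corresponding ring:

- **(sc)** $R(\bar r,\mathcal C)=R(\bar r,k,D)$, with $D$ irreducible;
- **(st)** $R(\bar r,\mathcal C)=R(\bar r,k,\mathbf 1\oplus\mathbf 1)$.

Let $\mathfrak u\subset R(\bar r,\mathcal C)$ be the ideal generated by the entries of $r(\sigma)-1$, where $r$ is the universal lift and $\sigma$ runs over inertia.

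In case (sc), let $\pi$ be the supercuspidal representation attached to $D$. By [BuH, §15] we have $\pi=\operatorname{c-Ind}_{\mathfrak K}^G\lambda$, where $\mathfrak K$ is either $\mathbf Q_p^\times\mathrm{GL}_2(\mathbf Z_p)$ or the normaliser of the standard Iwahori subgroup. Let $K$ be the maximal compact subgroup of $\mathfrak K$, and let $\Pi\in\mathfrak K$ be $p$ or $\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$, respectively. The following is well known (compare [Cas]).

**Lemma 2.1.** *After twisting $\pi$ by a character of finite order, there are $n\ge1$ and a basis $(v_a)$ of $\lambda$, indexed by $(\mathbf Z/p^n)^\times$, with the following properties. The $v_a$ are eigenvectors of $N_0$ for the distinct characters of order $p^n$, and $T_0$ permutes them transitively.*

*Proof.* We have $G=P\mathfrak K$ and $P\cap\mathfrak K=T_0N_0$, so $\pi|_P=\operatorname{c-Ind}_{T_0N_0}^P\lambda$. The Kirillov model shows that $\pi|_P$ is irreducible, and hence so is $\lambda|_{T_0N_0}$. The characters of $N_0$ in $\lambda$ therefore form one $T_0$-orbit. They are nontrivial because $\pi$ has no Jacquet module; let $p^n$ be their order. Each eigenspace is irreducible under the abelian group $1+p^n\mathbf Z_p\subset T_0$, so it is a line. This group acts on all these lines by the same character, which we remove by twisting. ∎

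Twisting does not change the isomorphism class of $R(\bar r,\mathcal C)$, so we assume from now on that $\pi$ is as in the lemma. We put $v=\sum_av_a$, and let $(v_a^\vee)$ be the dual basis of $\lambda^\vee$.

### 2.2. Globalisation

Globalisation by CM forms is also used in [Bao]. We need some control of the tame level, which we obtain by the method of Chevalley [Ch].

**Lemma 2.2.** *Suppose $\bar r$ is semisimple. After enlarging $\mathbf F$, there is an odd dihedral representation $\bar\rho:G_{\mathbf Q}\to\mathrm{GL}_2(\mathbf F)$ such that:*

1. *$\bar\rho|_{G_{\mathbf Q_p}}\cong\bar r$, and $\bar\rho|_{G_{\mathbf Q(\zeta_p)}}$ is absolutely irreducible;*
2. *the prime-to-$p$ conductor $N$ of $\bar\rho$ is squarefree and at least $5$;*
3. *if $\ell\mid N$, then $\ell\not\equiv1\pmod p$, and $\bar\rho|_{G_{\mathbf Q_\ell}}$ is the sum of an unramified and a ramified character.*

*Proof.* Choose a prime $\ell_0\ge7$ with $\ell_0\equiv3\pmod4$ and $\ell_0\not\equiv0,1\pmod p$, such that $p$ is split or inert in $E=\mathbf Q(\sqrt{-\ell_0})$ according as $\bar r$ is reducible or not. This is possible because $p\ge5$. Then $\bar r$ is induced from a character $\chi_p$ of $(E\otimes\mathbf Q_p)^\times$. Put $U=\mathcal O_E[1/p]^\times$.

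Call a prime $\mathfrak l$ of $E$ *good* if it lies over a split prime $\ell\not\equiv0,1\pmod p$. All good primes chosen below lie over distinct rational primes. First choose one or two good primes with $\ell\equiv3\pmod4$, such that the product $\chi'$ of $\chi_p|_U$ with their quadratic residue characters is trivial on $-1$. Let $m$ be the order of $\chi'$; it is prime to $p$.

Let $\gamma\in U\smallsetminus\pm U^m$. Then $\gamma$ is not a $2m$-th power in $E'=E(\mu_{2m})$, since $H^1(E'/E,\mu_{2m})$ is killed by $\#\mu(E)=2$. Also $E'(\mu_p)\ne E'$. A group is not the union of two proper subgroups, so Chebotarev's theorem gives infinitely many good primes modulo which $\gamma$ is not a $2m$-th power. Choose one for each class of such $\gamma$ in the finite group $U/U^{2m}$. Then $\chi'$ factors through the image of $U$ in the product of the multiplicative groups of their residue fields.

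It follows that $\chi_p$ extends to an idele class character $\chi$ with values in $\overline{\mathbf F}_p^\times$ which, away from $p$, is ramified only at the chosen primes, and tamely so. It is ramified at the first chosen prime and unramified at its conjugate. Hence $\bar\rho=\operatorname{Ind}_E^{\mathbf Q}\chi$ has the required properties. ∎

Until the end of section 5 we assume that $\bar r$ is semisimple, and we fix such a $\bar\rho$. Let $\psi$ be the lift of $\det\bar\rho$ which is unramified outside $Np$ and agrees with $\delta$ on inertia at $p$. It is unique by (3). After an unramified twist of $D$ and $\delta$ by a character congruent to $1$, we may assume that $\psi|_{G_{\mathbf Q_p}}=\delta$.

For $\ell\mid N$, condition (3) gives $H^2(G_{\mathbf Q_\ell},\operatorname{ad}^0\bar\rho)=0$, so the local framed ring is formally smooth. It also shows that every lift of $\bar\rho|_{G_{\mathbf Q_\ell}}$ is the sum of an unramified and a tamely ramified character. Let $\alpha_\ell$ be the Frobenius eigenvalue on the unramified summand of $\bar\rho|_{G_{\mathbf Q_\ell}}$.

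## 3. Hecke algebras

Let $Q$ be a squarefree product of primes $\ell\equiv1\pmod p$, not dividing $N$, at which $\bar\rho(\mathrm{Frob}_\ell)$ has distinct eigenvalues. Choose one eigenvalue $\alpha_\ell$ for each. Let $\Delta_Q$ be the maximal $p$-quotient of $(\mathbf Z/Q)^\times$, and let $\Gamma_Q$ be the kernel of $\Gamma_1(N)\cap\Gamma_0(Q)\to\Delta_Q$. The compactified modular curve $X$ of level $\Gamma_Q$ is smooth over $\mathcal O$. We use the model in which the cusp $\infty$ is rational. The group $\Delta_Q$ acts freely on $X$, including at the cusps.

Let $R_Q$ be the universal ring for deformations of $\bar\rho$ with determinant $\psi$, unramified outside $NpQ$. At $\ell\mid Q$ the universal deformation is a sum of two characters, whose restrictions to inertia factor through $\Delta_Q$ [DDT, §2]. So there is a unique character $\varepsilon:G_{\mathbf Q}\to\Delta_Q\to R_Q^\times$ such that, in $\rho_Q=\rho^{\rm univ}\otimes\varepsilon$, the summands lifting the $\alpha_\ell$ are unramified. This makes $R_Q$ an $\mathcal O[\Delta_Q]$-algebra.

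Let $\mathbf S_k$ be the space of cusp forms of weight $k$, tame level $\Gamma_Q$ and arbitrary level at $p$. Let $\mathfrak m$ be the maximal ideal of the Hecke algebra away from $p$ given by $\bar\rho$ and by $U_\ell\equiv\alpha_\ell$ for $\ell\mid NQ$. By local-global compatibility,
$$(\mathbf S_k)_{\mathfrak m}\otimes\overline{\mathbf Q}_p=\bigoplus_g\pi_{g,p}.\tag{3.1}$$
Here $g$ runs over the newforms such that $\rho_g$ lifts $\bar\rho$, is unramified outside $NpQ$, and has an unramified summand lifting $\alpha_\ell$ at each $\ell\mid Q$. We replace each $g$ by its stabilisation with $U_\ell\equiv\alpha_\ell$ for $\ell\mid Q$.

Let $\mathcal P_Q$ be the set of those $g$ such that $\det\rho_g=\psi\varepsilon_g^2$ for a character $\varepsilon_g$ of $\Delta_Q$, and $\rho_g\otimes\varepsilon_g^{-1}$ satisfies $\mathcal C$ at $p$. Let $\mathbf T_Q$ be the image of $R_Q$ in $\prod_{\mathcal P_Q}\overline{\mathbf Q}_p$.

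For $p\nmid m$, the coefficients $a_m(g)$ are the values of an element $t_m\in\mathbf T_Q$. Indeed, $t_\ell$ is a trace of $\rho_Q$ for $\ell\nmid NpQ$, and is the value of an unramified summand for $\ell\mid NQ$. Put
$$V_Q=\Big\{\sum_{p\nmid m}f(t_m)q^m: f\in\operatorname{Hom}_{\mathcal O}(\mathbf T_Q,L)\Big\},\qquad \Lambda_Q=V_Q\cap\mathcal O[[q]].$$
Thus $V_Q\otimes\overline{\mathbf Q}_p$ is spanned by the series $g^\flat=\sum_{p\nmid m}a_m(g)q^m$ with $g\in\mathcal P_Q$.

**Lemma 3.1.** *The $t_m$ span $\mathbf T_Q$ over $\mathcal O$. Hence $\Lambda_Q=\operatorname{Hom}_{\mathcal O}(\mathbf T_Q,\mathcal O)$.*

*Proof.* Their span is closed, and $t_\ell t_m=t_{\ell m}$ for almost all $\ell$. By Chebotarev's theorem, the span is stable under all traces of $\rho_Q$. The ring generated by these traces contains the values of $\det\rho_Q$, hence those of $\varepsilon$, and hence the traces of $\rho^{\rm univ}$. So it is $\mathbf T_Q$. Finally, $t_1=1$. ∎

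We will detect freeness with the following standard lemma (compare [Na]).

**Lemma 3.2.** *Let a finite $p$-group $\Delta$ act freely on a projective flat curve $Y$ over $\mathcal O$. Let $\mathcal G$ be an equivariant coherent sheaf, flat over $\mathcal O$. If $H^i(Y,\mathcal G/\varpi)=0$ for some $i\in\{0,1\}$, then $H^{1-i}(Y,\mathcal G)$ is free over $\mathcal O[\Delta]$.*

*Proof.* The Čech complex for a $\Delta$-stable affine cover consists of flat $\mathcal O[\Delta]$-modules. So $R\Gamma(Y,\mathcal G)$ is represented by a complex $P^0\to P^1$ of finite free modules, whose differential has entries in the maximal ideal. Modulo $\varpi$, the cokernel is nonzero if $P^1\ne0$. The kernel contains the socle of $P^0/\varpi$, so it is nonzero if $P^0\ne0$. Hence $P^i=0$. ∎

## 4. Supercuspidal lattices

In this section we are in case (sc).

### 4.1. Two dual bundles

If $K=\mathrm{GL}_2(\mathbf Z_p)$, put $Y=X$. Otherwise let $Y$ be the Deligne–Rapoport model over $\mathcal O$ of level $\Gamma_Q\cap\Gamma_0(p)$ [DR]. In both cases $Y$ is normal and Gorenstein, with reduced special fibre. The element $\Pi$ acts on $Y$ and permutes the components of the special fibre transitively. Let $z_\infty$ be the component through $\infty$.

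Choose an open subgroup $K'\subset K$, normal in $\mathfrak K$, which acts trivially on $\lambda$. Let $\mathrm{pr}:\widetilde X\to Y_L$ be the corresponding $K/K'$-cover, and let $\widetilde Y$ be the normalisation of $Y$ in $\widetilde X$. On $Y_L$ consider the vector bundles
$$\mathcal E=\operatorname{Hom}_K\big(\lambda,\mathrm{pr}_*\,\omega^k(-\mathrm{cusps})\big),\qquad \mathcal E'=\operatorname{Hom}_K\big(\lambda^\vee,\mathrm{pr}_*\,\omega^{2-k}\big).$$
We have $H^0(\mathcal E)=\operatorname{Hom}_K(\lambda,\mathbf S_k)$. By the Kodaira–Spencer isomorphism and duality for $\mathrm{pr}$, the formula
$$\langle\phi,\phi'\rangle=\sum_a\phi(v_a)\,\phi'(v_a^\vee)$$
identifies $\mathcal E$ with $\mathcal Hom(\mathcal E',\Omega^1_{Y_L})$.

We now put norms on these bundles. If $Y=X$, let $\mathcal L=\omega^2$. Otherwise let $\mathcal L$ be the tensor product of the pullbacks of $\omega$ by the two degeneracy maps; the universal isogeny identifies it with $\omega^2$ on $Y_L$. In either case $\mathcal L$ is ample. For a component $\widetilde z$ of $\widetilde Y_{\mathbf F}$ and a rational section $s$ of $\omega^j$, let $\|s\|_{\widetilde z}$ be the square root of the norm at $\widetilde z$ of $s^2$, viewed as a section of $\mathcal L^j$. The group $K$ preserves this family of norms. The element $\Pi$ multiplies them all by one constant, because in the Iwahori case it exchanges the two factors of $\mathcal L$.

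As $\mathfrak K$ is compact modulo its centre, after enlarging $L$ there is a $K$-stable lattice $\Theta\subset\lambda^\vee$ such that $\Pi\Theta$ is a multiple of $\Theta$. For a component $z$ of $Y_{\mathbf F}$ and a rational section $\phi'$ of $\mathcal E'$, put
$$\|\phi'\|_z=\max_{u\in\Theta}\|\phi'(u)\|_{\widetilde z}.$$
Here $\widetilde z$ is any component above $z$; the choice is immaterial because $K$ permutes these components transitively. We give $\mathcal E$ the dual norms, using the dualising sheaf $\omega_{Y/\mathcal O}$ to put norms on $\Omega^1_{Y_L}$.

The operator $w:\phi\mapsto\Pi\circ\phi\circ\lambda(\Pi)^{-1}$ permutes the norms on $\mathcal E$, up to one constant factor. The same holds for its analogue on $\mathcal E'$.

**Lemma 4.1.** *Up to constant factors independent of $Q$, the norm $\|\phi'\|_{z_\infty}$ is the largest Gauss norm of the $q$-expansions of the $\phi'(v_a^\vee)$, and $\|\phi\|_{z_\infty}$ is the Gauss norm of the $q$-expansion of $\phi(v)$. Moreover, every $\phi'(u)$ with $\phi'$ regular at $\infty$ vanishes at the cusps above $\infty$.*

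*Proof.* The completed local ring of $Y$ at the reduction of $\infty$ is $\mathcal O[[q]]$. Normalisation commutes with completion. So over this ring $\widetilde Y$ is induced from the cover $\mathcal O[[q^{1/p^c}]]$, whose group is the image of $N_0$ in $K/K'$, of order $p^c$ say. There the norm $\|\cdot\|_{\widetilde z}$ is a constant multiple of the Gauss norm.

By Frobenius reciprocity and Lemma 2.1, the completion of $\mathcal E'$ consists of the tuples
$$\phi'(v_a^\vee)\in q^{e_a}\mathcal O[[q]][1/p],$$
where the $e_a\in(0,1)$ are the distinct fractions with exact denominator $p^n$. This proves the last assertion. Since the exponents lie in distinct classes modulo $\mathbf Z$, the Gauss norm of $\phi'(\sum_a c_av_a^\vee)$ is $\max_a|c_a|\,|\phi'(v_a^\vee)|$. The projection of $\Theta$ to the $a$-th coordinate is independent of $a$, because $T_0$ stabilises $\Theta$ and permutes the $v_a^\vee$ transitively. This proves the first assertion.

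Thus the unit ball of $\mathcal E'$ has completion $\bigoplus_aq^{e_a}\mathcal O[[q]]$, up to a scalar. Its dual with values in $\mathcal O[[q]]\,dq$ is $\bigoplus_aq^{1-e_a}\mathcal O[[q]]\,dq/q$. The coordinates here are the $\phi(v_a)$. Their exponents again lie in distinct classes, so their largest Gauss norm is that of $\phi(v)$. ∎

Enlarging $L$, independently of $Q$, we may therefore assume that all these norms take values in $|L|$. Let $\mathcal G$ be the reflexive sheaf on $Y$ of sections of $\mathcal E'$ with norm at most $1$ at every $z$. Then $\mathcal F=\mathcal Hom(\mathcal G,\omega_{Y/\mathcal O})$ is the sheaf of sections of $\mathcal E$ with norm at most $1$ at every $z$.

### 4.2. Freeness

**Lemma 4.2.** *We have $H^0(Y,\mathcal G/\varpi)=0$.*

*Proof.* Lift a global section locally to sections $\phi'$ of $\mathcal G$, and let $u\in\Theta$. As $\widetilde Y$ is normal, each $\phi'(u)^2$ is a regular section of $\mathcal L^{2-k}$. Two lifts differ by a section of $\varpi\mathcal G$. So on each reduced component $\widetilde z$ the sections $\phi'(u)^2$ glue to a global section of $\mathcal L^{2-k}|_{\widetilde z}$.

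This line bundle has degree at most $0$. By Lemma 4.1 and its translate by $\Pi$, the section vanishes at a cusp of $\widetilde z$. Hence it is zero. It follows that $\|\phi'\|_z<1$ for every $z$. Since the norms take values in $|L|$, we get $\phi'\in\varpi\mathcal G$. ∎

**Proposition 4.3.** *In case (sc), $\Lambda_Q$ is free over $\mathcal O[\Delta_Q]$.*

*Proof.* By Lemmas 3.2 and 4.2, $H^1(Y,\mathcal G)$ is free over $\mathcal O[\Delta_Q]$. By duality, so is $H^0(Y,\mathcal F)$.

The diamond operators at $NQ$ preserve each norm. The form $\phi(v)$ is $T_0$-invariant, so the Hecke operators away from $p$ act on its $q$-expansion by the usual formulas. They do not increase $\|\cdot\|_{z_\infty}$, and they commute with $w$. So they preserve $H^0(Y,\mathcal F)$, and $H^0(Y,\mathcal F)_{\mathfrak m}$ is a direct summand.

Suppose that $g$ in (3.1) contributes to $\operatorname{Hom}_K(\lambda,\mathbf S_k)_{\mathfrak m}$. Then $\det\rho_g$ agrees with $\psi$ on inertia outside $Q$, so $\det\rho_g=\psi\varepsilon_g^2$ for a character $\varepsilon_g$ of $\Delta_Q$. Comparing central characters at $p$, we see that $w^2$ acts on the localisation as an element of $\Delta_Q$. In particular $w$ has finite order there, so its constant factor is $1$ and it preserves $H^0(Y,\mathcal F)_{\mathfrak m}$.

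Let $H^+$ be the direct summand on which $w$ has $p$-power order. It is free over $\mathcal O[\Delta_Q]$. On $H^+[1/p]$, the operator $w$ is a power of $w^2$, so it lies in $\Delta_Q$. Hence the norms at the different $z$ agree on this space. By Lemma 4.1, $H^+$ is, up to a scalar, the set of $\phi\in H^+[1/p]$ such that $\phi(v)$ has integral $q$-expansion.

By Frobenius reciprocity, $g$ contributes to $H^+[1/p]$ exactly when $\pi_{g,p}$ is the twist of $\pi$ by the local component of $\varepsilon_g$. This means that $g\in\mathcal P_Q$. The contribution is then a line, spanned by some $\phi_g$. The Kirillov function of $\phi_g(v)$ is $T_0$-invariant, and by Lemma 2.1 it is supported on $p^{-n}\mathbf Z_p^\times$. So $\phi_g(v)$ is a nonzero multiple of $g^\flat(q^{1/p^n})$. Therefore $\phi\mapsto\phi(v)$ identifies $H^+$ with a multiple of $\Lambda_Q$. The two actions of $\Delta_Q$ differ only by the automorphism $d\mapsto d^2$. ∎

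## 5. Semistable lattices

We now turn to case (st). Let $\mathrm{pr}:Y\to X$ be the Deligne–Rapoport model of level $\Gamma_Q\cap\Gamma^0(p)$. Its special fibre consists of two copies $Z'$ and $Z''$ of $X_{\mathbf F}$, crossing at the supersingular points. The map $\mathrm{pr}$ is the Frobenius on $Z'$ and an isomorphism on $Z''$. There are two cusps above $\infty$, with local rings $\mathcal O[[q^{1/p}]]$ on $Z'$ and $\mathcal O[[q]]$ on $Z''$. We denote the two expansions of a form $f$ by $f'$ and $f''$, and write
$$f'-f''=f^\flat+f^\natural,$$
where $f^\natural$ is the part with integral exponents. Both $f^\flat$ and $f^\natural$ depend only on the class of $f$ modulo forms on $X$.

Put $\mathcal F_0=\mathrm{pr}_*\mathcal O_Y/\mathcal O_X$, a vector bundle of rank $p$.

**Lemma 5.1.** *For $k\ge2$ we have $H^1(X,\mathcal F_0\otimes\omega^k)=0$ and $H^0(X_L,\mathcal F_0\otimes\omega^k)=M_k(Y)/M_k(X)$. The map $f\mapsto f^\flat$ is injective on this space.*

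*Proof.* Let $d=\deg\omega$. There are $(p-1)d$ supersingular points, and a line bundle of degree at least $2d$ on $X_{\mathbf F}$ has no $H^1$. On $Y_{\mathbf F}$, the bundle $\mathrm{pr}^*\omega^k$ is an extension of a bundle of degree $kd$ on $Z''$ by a bundle of degree $(pk-p+1)d$ on $Z'$. This gives the first two assertions.

If $f^\flat=0$, then $f$ is invariant under $\Gamma_Q\cap\Gamma^0(p)$ and $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. These generate $\Gamma_Q$. ∎

Let $\mathfrak o$ and $\mathfrak o'$ be the completed local rings of $X$ and $Y$ at the generic points of $X_{\mathbf F}$ and $Z'$. Then
$$\mathcal F_0\otimes\mathfrak o=(\mathfrak o'\times\mathfrak o)/\mathfrak o\cong\mathfrak o',$$
by the difference of the two coordinates. For $j\ge0$, define the coherent sheaf
$$\mathcal F_j=\varpi^{-j}\ker\big(\mathcal F_0\to(\mathfrak o'/\mathfrak o)/\varpi^j\big).$$
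Extending scalars from $\mathfrak o$ to the $p$-adic completion of $\mathcal O((q))$ turns $\mathcal F_0\to\mathfrak o'/\mathfrak o$ into $f\mapsto f^\flat$. So $H^0(X,\mathcal F_j\otimes\omega^k)$ consists of the classes $f$ such that $f^\flat$ and $\varpi^jf^\natural$ are integral.

**Lemma 5.2.** *There are integers $n_1\le n_2\le\cdots$, independent of $Q$ and tending to infinity, such that*
$$(\mathcal F_j/\mathcal F_{j-1})\otimes\omega^k\cong\omega^{k_j}|_{X_{\mathbf F}},\qquad k_j=k-(p-1)n_j.$$
*On $q$-expansions this isomorphism is $f\mapsto\varpi^jf^\natural \bmod\varpi$.*

*Proof.* Multiplication by $\varpi^j$ embeds $\mathcal F_j/\mathcal F_{j-1}$ in $\mathcal F_0/\varpi$. Taking the difference of the restrictions to $Z'$ and $Z''$ gives regular functions on $Z'$. By the definition of $\mathcal F_j$, they lie in the function field of $X_{\mathbf F}$. So $\mathcal F_j/\mathcal F_{j-1}$ is identified with an ideal $\mathcal J_j\subset\mathcal O_{X_{\mathbf F}}$, and $\mathcal J_{j+1}\subset\mathcal J_j$.

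Away from the supersingular points, $Y$ modulo $\varpi^j$ is a disjoint union of two pieces. The idempotent of the piece supported on $Z'$ shows that $\mathcal J_j$ is the unit ideal there.

Now let $x$ be a supersingular point. The definition of $\mathcal F_j$ commutes with passage to the completed strict local ring at $x$. By the Serre–Tate theorem, the map from this ring to the corresponding local ring of $Y$ is, up to isomorphism, independent of $x$ and $Q$. The branch $Z'$ is singled out as the one on which $\mathrm{pr}$ is inseparable. Hence $\mathcal J_j$ vanishes to the same order $n_j$ at every $x$, and $n_j$ does not depend on $Q$. Division by the $n_j$-th power of the Hasse invariant gives the isomorphism.

Suppose that the $n_j$ were bounded, and take $k$ large. Then all $H^1(X,\mathcal F_j\otimes\omega^k)$ vanish, and the modules $H^0(X,\mathcal F_j\otimes\omega^k)$ increase strictly. But their union is a lattice, because $f\mapsto f^\flat$ is injective. This is a contradiction. ∎

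**Proposition 5.3.** *In case (st) there is an integer $s\ge0$, independent of $Q$, and a $\mathbf T_Q$-stable sublattice $\Lambda'_Q\subset\Lambda_Q$, free over $\mathcal O[\Delta_Q]$, such that $\mathfrak u^s\Lambda_Q\subset\Lambda'_Q$.*

The ideal $\mathfrak u\mathbf T_Q$ is defined using any framing, and does not depend on it.

*Proof.* The second expansion $f''$ is the expansion at $\infty$ of a translate of $f$ by an element of $\mathrm{GL}_2(\mathbf Z_p)$. So the Hecke operators away from $p$ act on $f^\flat$ and $f^\natural$ by the usual formulas. They preserve $H_j=H^0(X,\mathcal F_j\otimes\omega^k)$, and the injections
$$H_j/H_{j-1}\hookrightarrow H^0(X_{\mathbf F},\omega^{k_j})\tag{5.1}$$
are Hecke equivariant.

Each $g\in\mathcal P_Q$, whether old or new at $p$, contributes one line to $(M_k(Y)/M_k(X))_{\mathfrak m}$, and no other form contributes. This line is spanned by $g(q^{1/p})$, whose image under $f\mapsto f^\flat$ is $g^\flat(q^{1/p})$. Thus $\bigcup_j(H_j)_{\mathfrak m}\cong\Lambda_Q$.

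Let $j_0$ be the last index with $k_{j_0}\ge2$, or $j_0=0$ if there is none. Lemmas 5.1 and 5.2 give $H^1(X,\mathcal F_{j_0}\otimes\omega^k)=0$, and so the same holds modulo $\varpi$. By Lemma 3.2, $\Lambda'_Q=(H_{j_0})_{\mathfrak m}$ is free.

For $j>j_0$ we have $k_j\le1$. If $k_j\le0$, the target of (5.1) consists of constants at most, so it vanishes after localisation at $\mathfrak m$. Suppose that $k_j=1$. By [CS, Theorem 1.1], the Galois determinant with values in the Hecke algebra of Katz forms of weight one and level prime to $p$ is unramified at $p$. Since $\bar\rho$ is absolutely irreducible, $\rho_Q$ is then unramified at $p$ over the quotient of $\mathbf T_Q$ which acts faithfully on $(H_j/H_{j-1})_{\mathfrak m}$. So $\mathfrak u$ kills this module. We take $s$ to be the number of $j$ with $k_j=1$. ∎

## 6. Patching

**Proposition 6.1.** *Let $\bar r$ be semisimple, and put $R=R(\bar r,\mathcal C)$. In case (sc), $R$ is Cohen–Macaulay. In case (st), $R_{\mathfrak p}$ is Cohen–Macaulay for every prime $\mathfrak p\not\supset\mathfrak u$.*

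*Proof.* We may assume $R\ne0$. In case (sc), put $s=0$ and $\Lambda'_Q=\Lambda_Q$. In both cases, Lemma 3.1 and Propositions 4.3 and 5.3 show that $M_Q=\operatorname{Hom}_{\mathcal O}(\Lambda'_Q,\mathcal O)$ is a $\mathbf T_Q$-module, free over $\mathcal O[\Delta_Q]$, with
$$\mathfrak u^sM_Q\subset\mathbf T_Q\subset M_Q\subset\mathbf T_Q[1/p].$$

The forms in $\mathcal P_Q$ with $\varepsilon_g=1$ are those in $\mathcal P_1$, the set obtained for $Q=1$. So the module of $\Delta_Q$-coinvariants of $M_Q$ is a lattice in $\mathbf T_1[1/p]$ which contains $\mathbf T_1$ and is carried into $\mathbf T_1$ by $\mathfrak u^s$. Each $\rho_g$ is ramified at $p$, so $\mathfrak u\mathbf T_1$ has finite index in $\mathbf T_1$. Hence there are only finitely many such lattices.

Choose a sequence of Taylor–Wiles levels $Q$ as in [K2, Proposition 3.2.5]; its hypotheses hold by Lemma 2.2. After passing to a subsequence, the coinvariants are a fixed lattice $M$. We patch the framed modules $M_Q$ as in [K2, §3.3], keeping track of the elements $1\in M_Q$. The local rings at $\ell\mid N$ are formally smooth, so we obtain:

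- a power series ring $R_\infty$ over $R$, and a power series ring $S_\infty$ over $\mathcal O$ of the same dimension;
- a finite $R_\infty$-module $M_\infty$, on which $S_\infty$ acts through $R_\infty$, which is finite free over $S_\infty$ and has $M$ as a quotient;
- an element $m_\infty\in M_\infty$ with $\mathfrak u^sM_\infty\subset R_\infty m_\infty$.

The last inclusion holds in every finite quotient used in the construction, and so it holds in the limit. The module $M_\infty$ is maximal Cohen–Macaulay, so its support is a union of irreducible components.

We claim that every component occurs. For each component of $R$, there is a lift of $\bar\rho$ with determinant $\psi$, unramified outside $Np$, whose restriction at $p$ lies on that component. This is the main theorem of [EGPZ]; over $\mathbf Q$, see also [HP, Proposition 8.4]. For $p\ge5$, every odd irreducible two-dimensional geometric representation of $G_{\mathbf Q}$ with distinct Hodge–Tate weights is modular up to twist [Pan, Theorem 1.0.4], by work of Kisin, Emerton, Hu–Tan, Pan and others. So the lift is $\rho_g$ for some $g\in\mathcal P_1$, and it defines a point in the support of $M$. Since $\pi_{g,p}$ is generic, the corresponding point of $R[1/p]$ is smooth [Al, Theorem D]. It therefore lies on only one component, which proves the claim.

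As $R_\infty$ is reduced, $M_\infty$ is faithful. At any prime not containing $\mathfrak u^s$ it is also cyclic. So the localisation of $R_\infty$ there is isomorphic to that of $M_\infty$, and is Cohen–Macaulay. The proposition follows, since $R\to R_\infty$ is faithfully flat. ∎

**Theorem 6.2.** *Let $p\ge5$ and $k\ge2$, and let $\bar r:G_{\mathbf Q_p}\to\mathrm{GL}_2(\mathbf F)$ be continuous.*

1. *For every irreducible Weil–Deligne representation $D$, the ring $R(\bar r,k,D)$ is Cohen–Macaulay.*
2. *If $\bar r$ is ramified, the semistable ring $R(\bar r,k,\mathbf 1\oplus\mathbf 1)$ is Cohen–Macaulay.*

*Proof.* For semisimple $\bar r$ this is Proposition 6.1, since $\mathfrak u$ is the unit ideal when $\bar r$ is ramified. Otherwise, apply Proposition 6.1 to $\bar r^{\rm ss}$ and use Proposition A.1. ∎

**Corollary 6.3.** *If $\bar r$ has only scalar endomorphisms and $\tau$ is reducible, then $R(\bar r,k,\tau)$ is Cohen–Macaulay.*

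*Proof.* If $\tau$ is scalar, we twist and use Theorem 6.2(2); no twist of $\bar r$ is unramified. If $\tau$ is a sum of distinct characters which extend to the Weil group, this is [HP, Theorem 1.1]. In the remaining case $R(\bar r,k,\tau)=R(\bar r,k,D)$ for an irreducible $D$. ∎

## 7. Irreducible inertial types

We now show that Corollary 6.3 does not extend to irreducible $\tau$. Put $h=(p-1)/2$. Let $\bar r$ be irreducible, with restriction to inertia $\omega_2^{h+1}\oplus\omega_2^{p(h+1)}$, where $\omega_2$ is a fundamental character of level two. Let $\eta'$ be a ramified quadratic character of $G_{\mathbf Q_p}$, and let $\delta$ agree with $\chi_{\rm cyc}\eta'$ on inertia.

Let $\tau$ be the type of a simple supercuspidal representation whose central character is quadratic and nontrivial on $\mathbf Z_p^\times$. Its $\mathrm{GL}_2(\mathbf Z_p)$-type $\sigma(\tau)$ is induced from a character of $\mathbf Z_p^\times I_1$, where $I_1$ is the pro-$p$ Iwahori subgroup. The corresponding representations $D$ and $D\otimes\eta$ are induced from a ramified quadratic extension. We choose $\eta'$ to be the character of that extension, so that $D\otimes\eta'\cong D$.

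**Theorem 7.1.** *For these $\bar r$ and $\tau$, the ring $R(\bar r,2,\tau)$ is not Cohen–Macaulay.*

*Proof.* We use unframed rings. We have $\operatorname{ad}^0\bar r=\eta\oplus\eta'\oplus\eta\eta'$, so the universal ring $S$ with determinant $\delta$ is a power series ring in three variables over $\mathcal O$. The commuting involutions given by twisting by $\eta$ and $\eta'$ act on $S$. On the tangent space $H^1(\operatorname{ad}^0\bar r)$, the involution $\eta$ has eigenvalues $1,-1,-1$.

The Serre weights of $\bar r$ are $\sigma_1=\operatorname{Sym}^h$ and $\sigma_2=\operatorname{Sym}^h\otimes\det^h$. Let $C_1,C_2\subset\operatorname{Spec}S/\varpi$ be the special fibres of the corresponding Fontaine–Laffaille rings. By [Pa, Theorem 1.1], the special fibre of any potentially semistable ring has cycle $m_1C_1+m_2C_2$. Here $m_i$ is the multiplicity of $\sigma_i$ in the reduction of the associated locally algebraic type.

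For the tame type $\mathbf 1\oplus\eta'$ in weight $2$, both multiplicities are $1$. The ring is then $\mathcal O[[x,y]]/(xy-pu)$ with $u$ a unit [Sav, Theorem 6.22]. So the reduced union $C=C_1\cup C_2$ is a node. Let $J\subset S/\varpi$ be its ideal.

The involution $\eta$ preserves each $C_i$, and $\eta'$ exchanges them. So $\eta$ acts by the same sign on their two distinct tangent lines, and this sign must be $-1$. The ideal $J$ is generated by a linear equation for the tangent plane and an equation with leading term $xy$. It follows that $\eta$ acts trivially on the two-dimensional space $J\otimes\mathbf F$. Hence $J$ has two $\eta$-invariant generators $\bar f_1,\bar f_2$.

Let $A_\pm=S/I_\pm$ be the rings attached to $D$ and $D\otimes\eta$. They are exchanged by $\eta$ and preserved by $\eta'$. The reduction of $\sigma(\tau)$ has the same constituents as the sum of all principal series of $\mathrm{GL}_2(\mathbf F_p)$ with the given central character. So it contains each $\sigma_i$ twice. Thus each $A_\pm/\varpi$ has cycle $C_1+C_2$. By Theorem 6.2(1) these rings have no embedded primes, so $A_\pm/\varpi=\mathcal O_C$.

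Let $b\ge1$ be maximal such that $I_+\equiv I_-\pmod{\varpi^b}$. We can write
$$I_+=(f_1,f_2),\qquad I_-=(f_1+\varpi^bg_1,\ f_2+\varpi^bg_2),$$
with $f_i$ lifting $\bar f_i$. The map $\bar f_i\mapsto g_i$ is a canonical nonzero element $\nu\in\operatorname{Hom}(J/J^2,\mathcal O_C)$, measuring the difference between the two deformations of $C$. It satisfies $\eta\nu=-\nu$ and $\eta'\nu=\nu$.

The first identity shows that the images of the $g_i$ in $\mathcal O_C$ are anti-invariant under $\eta$, so they are not units. The second shows that the ideal they generate is nonzero on both branches of $C$. Hence $A_+/(g_1,g_2,\varpi)$ is nonzero and of finite length. The generic fibres of $A_+$ and $A_-$ are disjoint, so $A_+/(g_1,g_2)$ is killed by a power of $\varpi$. It is therefore nonzero and of finite length too.

Multiplication by $\varpi^b$ embeds this module in $S/(I_++I_-)=A_+/\varpi^b(g_1,g_2)$, which thus has depth $0$. The exact sequence
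$$0\to S/(I_+\cap I_-)\to A_+\oplus A_-\to S/(I_++I_-)\to0$$
shows that the two-dimensional ring $S/(I_+\cap I_-)$ has depth $1$. This is the unframed form of $R(\bar r,2,\tau)$. ∎

## 8. Application to global deformation rings

We use the setting of [HP, §1.1]. Let $F$ be a totally real field in which $p$ splits completely. Let $\bar\rho:G_F\to\mathrm{GL}_2(\mathbf F)$ be modular and absolutely irreducible on $G_{F(\zeta_p)}$. If $p=5$, assume that the projective image of this restriction is not $A_5$.

Fix a determinant and a finite set of ramification. At some of the finite places away from $p$, fix the semisimplified inertial type. At each $v\mid p$, impose the potentially semistable condition with regular weights and type $\tau_v$. Assume that the local rings are nonzero, and let $R^{\rm glob}$ be the resulting global deformation ring.

**Corollary 8.1.** *Suppose that at each $v\mid p$ one of the following holds:*

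1. *$\tau_v$ is reducible and $\bar\rho|_{G_{F_v}}$ has only scalar endomorphisms;*
2. *$\tau_v$ is scalar and $\bar\rho|_{G_{F_v}}$ is not a twist of an unramified representation;*
3. *$\tau_v$ is reducible and is the type of a supercuspidal representation.*

*Then $R^{\rm glob}$ is reduced, finite and flat over $\mathcal O$. In particular, a surjection from $R^{\rm glob}$ to a Hecke algebra which is bijective on $\overline{\mathbf Q}_p$-points is an isomorphism.*

*Proof.* By [HP, Theorem 1.5 and §8], $R^{\rm glob}$ is finite over $\mathcal O$ with reduced generic fibre, and it is $p$-torsion free if the local rings above $p$ are Cohen–Macaulay. They are, by Theorem 6.2 and Corollary 6.3. ∎

## Appendix A. Passage to the semisimplification

Comparisons with $\bar r^{\rm ss}$ go back to [K3] and are used in [Bao]. We need a version with no genericity hypothesis. The graded ring below is a variant of the models in [WE] and [BIP].

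**Proposition A.1.** *Let $\bar r=\left(\begin{smallmatrix}\chi_1&\beta\\0&\chi_2\end{smallmatrix}\right)$ be nonsplit, put $\bar r_0=\chi_1\oplus\chi_2$, and suppose $R(\bar r,\mathcal C)\ne0$. Then the lift $\left(\begin{smallmatrix}\chi_1&t\beta\\0&\chi_2\end{smallmatrix}\right)$ of $\bar r_0$ to $\mathbf F[[t]]$ defines a prime $\mathfrak p$ of $R(\bar r_0,\mathcal C)$. If $R(\bar r_0,\mathcal C)_{\mathfrak p}$ is Cohen–Macaulay, so is $R(\bar r,\mathcal C)$. Moreover, $\mathfrak p\supset\mathfrak u$ only if $\bar r$ is unramified.*

*Proof.* Let $A$ be the framed deformation ring of $\bar r_0$. Conjugation by $\operatorname{diag}(t,1)$ grades each quotient of $A$ by a power of its maximal ideal. The entries of the universal lift have degrees $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and finitely many of them generate $A$ topologically. Let $A_i\subset A$ be the part of degree $i$. Then $A_0$ is complete local noetherian, and $B=\bigoplus_iA_i$ is an $A_0$-algebra of finite type. Its completion at the homogeneous maximal ideal is $A$, and the universal lift is defined over $B$.

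The lift in the statement gives a graded surjection $B\to\mathbf F[t]$. Let $\mathfrak q$ be its kernel, and let $\mathfrak n$ be the preimage of $(t-1)$.

We claim that $\widehat B_{\mathfrak n}$ is the framed deformation ring of $\bar r$. Let $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be a lift of $\bar r$ to an artinian local ring $S$. Then $\left(\begin{smallmatrix}a&tb\\c/t&d\end{smallmatrix}\right)$ has entries in the graded ring $S'=S[t,\mathfrak m_St^{-1}]$, and it lifts $\bar r_0$ to the $t$-adic completion of $S'$. The resulting map from $A$ respects degrees, so it sends $B$ to $S'$. Setting $t=1$ gives a map $\widehat B_{\mathfrak n}\to S$ inducing the given lift. It is unique because polynomials in the entries are dense in each $A_i$.

The kernel of $A\to R(\bar r_0,\mathcal C)$ is stable under conjugation by $\operatorname{diag}(t,1)$, for units $t$ in all finite extensions of $\mathcal O$. So it is generated by a homogeneous ideal $I\subset B$. The ring $B'=B/I$ embeds in its completion $R(\bar r_0,\mathcal C)$. Hence $B'$ is reduced and $\mathcal O$-flat, and by excellence so is $\widehat{B'_{\mathfrak n}}$.

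A $\overline{\mathbf Z}_p$-valued lift of $\bar r$ becomes a lift of $\bar r_0$ after conjugation by $\operatorname{diag}(t,1)$, for $|t|<1$ close enough to $1$. This changes neither condition $\mathcal C$ nor the vanishing of the homogeneous ideal $I$. Therefore $\widehat{B'_{\mathfrak n}}=R(\bar r,\mathcal C)$.

Since this ring is nonzero, $I\subset\mathfrak n$. As $\mathfrak q$ is the largest homogeneous ideal in $\mathfrak n$, we get $I\subset\mathfrak q$, which gives the prime $\mathfrak p$. The map $B'_{\mathfrak q}\to R(\bar r_0,\mathcal C)_{\mathfrak p}$ is flat and local, so if the target is Cohen–Macaulay then so is $B'_{\mathfrak q}$. Passing from $\mathfrak q$ to $\mathfrak n$ raises both depth and dimension by one [BH, Theorems 1.5.8 and 1.5.9]. So $B'_{\mathfrak n}$ and its completion are Cohen–Macaulay. The last assertion follows from the definition of $\mathfrak p$. ∎
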